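\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}

\title[Critical $L^p$ bounds beyond the logarithmic scale]{Sharp critical $L^p$ bounds beyond the logarithmic scale for almost every metric of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study $L^p$ norms of eigenfunctions and spectral clusters on closed manifolds of negative curvature, at and below the critical exponent, where the known gains over Sogge's bounds are logarithmic. For almost every smooth metric we prove the optimal spectral projection estimate, for all $p>2$, on windows of any prescribed width $\lambda^{-o(1)}$. For almost every metric of large finite smoothness, all eigenfunctions gain a power of $\lambda$ in every $L^p$ norm with $p>2$. The main step is square root cancellation in the wave kernel at times far beyond the Ehrenfest time.
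\end{abstract}
\maketitle

\section{Introduction}
Consider a closed connected Riemannian manifold $(M,g)$ of dimension $d\geq2$. Put $P=\sqrt{-\Delta_g}$, and let $e_\lambda$ be any function with $Pe_\lambda=\lambda e_\lambda$ and $\|e_\lambda\|_2=1$. Sogge \cite{So88} proved that for $2\le p\le\infty$
\begin{equation}\label{sogge}
\|\one_{[\lambda,\lambda+1]}(P)\|_{2\to p}\lesssim\lambda^{\mu(p)},\quad
\mu(p)=\max\Big\{\tfrac{d-1}2\big(\tfrac12-\tfrac1p\big),\ \tfrac{d-1}2-\tfrac dp\Big\}.
\end{equation}
The two expressions agree at the critical exponent $p_c=\frac{2(d+1)}{d-1}$, where both equal $1/p_c$. This estimate for unit windows is sharp on every manifold. In negative curvature, however, individual eigenfunctions should be much smaller. On surfaces the conjectured size is $O(\lambda^\veps)$ \cite{Sa}.

What has been proved in general is a logarithmic gain. This is due to B\'erard \cite{Be} for $p=\infty$, to Hassell and Tacy \cite{HT} for $p>p_c$, and to Blair and Sogge \cite{BS17,BS18} for $p<p_c$. The critical exponent is the hardest case, since concentration at points, along geodesics, and at all intermediate scales must be excluded together. Here Sogge \cite{So17} gained a power of $\log\log\lambda$, and Blair and Sogge \cite{BS19} a power of $\log\lambda$. After further progress in \cite{BHS}, Huang and Sogge \cite{HS} showed that in negative curvature
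\begin{equation}\label{HS}
\|\one_{[\lambda,\lambda+\delta]}(P)\|_{2\to p}\lesssim_p\lambda^{\mu(p)}\delta^{1/2},\qquad 2<p\le p_c,
\end{equation}
for $\delta=1/\log\lambda$, and hence for $1/\log\lambda\le\delta\le1$. See \cite{Bl,Zh} for recent work in this direction.

The factor $\delta^{1/2}$ is best possible, as one sees by cutting a unit window into $1/\delta$ pieces. Further progress along these lines therefore requires shorter windows, that is, control of the wave kernel at times $1/\delta\gg\log\lambda$. At time $t$ this kernel is a sum over exponentially many geodesics. The works above estimate the terms in absolute value, which gives B\'erard's bound $\lambda^{(d-1)/2}e^{Ct}$ and stops at a multiple of $\log\lambda$. We show that for almost every metric the sum has essentially complete cancellation, and for a much longer time.

We use ``almost every'' in the sense of prevalence \cite{HSY}, with an explicit probability measure. For each $j\geq1$ fix a smooth partition of unity $\{\psi_{j,i}\}_i$ on $M$, consisting of $O(2^{jd})$ nonnegative functions with $\|\psi_{j,i}\|_{C^n}\lesssim_n2^{jn}$, whose supports have diameter $O(2^{-j})$ and bounded overlap. Let $k\le\infty$, and set
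\begin{equation}\label{model}
\varphi=\sum_{j,i}\kappa_j\,\omega_{j,i}\,\psi_{j,i}.
\end{equation}
Here the $\omega_{j,i}$ are independent and uniform on $[-1,1]$, and $\kappa_j>0$ is a decreasing sequence with $\sum\kappa_j2^{jn}<\infty$ for each finite $n\le k$. Fix any $C^k$ metric $g_0$. We say that \emph{almost every} $C^k$ metric satisfying a curvature condition has a given property if, for a suitable sequence $\kappa_j$, the following holds for every $g_0$ and every $u\in C^k(M)$: almost surely, if $(u+\varphi)^{-1}g_0$ is a metric satisfying the curvature condition, then it has the property. Our sequences $\kappa_j$ may be multiplied by any small constant. So the metrics in question are in particular dense, and are so within each conformal class.

\begin{theorem}\label{T:smooth}
Let $\theta(\lambda)$ decrease to zero, arbitrarily slowly. Almost every $C^\infty$ metric of negative curvature satisfies, for all $2<p\le\infty$ and $\lambda\geq2$,
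\begin{equation}\label{mainbound}
\|\one_{[\lambda,\lambda+\delta]}(P)\|_{2\to p}\lesssim_p\lambda^{\mu(p)}\delta^{1/2},\qquad\lambda^{-\theta(\lambda)}\le\delta\le1.
\end{equation}
In particular $\|e_\lambda\|_p\lesssim_p\lambda^{\mu(p)-\theta(\lambda)/2}$ for all eigenfunctions.
\end{theorem}

For slowly decreasing $\theta$ this gain exceeds every power of $\log\lambda$. In finite smoothness it becomes a fixed power of $\lambda$.

\begin{theorem}\label{T:finite}
Let $0<a<b$. There are $k_0=k_0(d,a,b)$ and $\eta=\eta(d,a,b,p)>0$ such that, if $k_0\le k<\infty$, almost every $C^k$ metric with sectional curvatures in $(-b^2,-a^2)$ satisfies, for all $2<p\le\infty$ and $\lambda\geq2$,
\begin{equation}\label{finitebound}
\|\one_{[\lambda,\lambda+\delta]}(P)\|_{2\to p}\lesssim_p\lambda^{\mu(p)}(\delta\log\lambda)^{1/2},\qquad\lambda^{-\eta/k}\le\delta\le1.
\end{equation}
In particular $\|e_\lambda\|_p\lesssim_p\lambda^{\mu(p)-\eta/(3k)}$ for all eigenfunctions.
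\end{theorem}

The same analysis removes the exponential from B\'erard's bound.

\begin{theorem}\label{T:kernel}
Fix $\chi$ with $\widehat\chi\in C_0^\infty(\RR)$, let $\veps>0$, and let $\theta$ be as above. For almost every $C^\infty$ metric of negative curvature there is $C$ such that
\begin{equation}\label{kernelbound}
\sup_{x,y}\big|\big(\chi(P-\lambda)e^{-itP}\big)(x,y)\big|\lesssim\lambda^{\frac{d-1}2+\veps},\qquad C\log\lambda\le|t|\le\lambda^{\theta(\lambda)}.
\end{equation}
In the setting of Theorem \ref{T:finite} this holds for $C\log\lambda\le|t|\le\lambda^{\eta/k}$, with $k_0$ and $\eta$ depending on $d,a,b,\veps$.
\end{theorem}

The exponent $\frac{d-1}2$ is optimal, because the $L^2$ norm of the kernel does not depend on $t$ and is comparable to $\lambda^{(d-1)/2}$.

\begin{remark}\label{R:elliptic}
For $p\le p_c$, genericity alone cannot give such results. An elliptic closed geodesic on a surface survives small perturbations of the metric, and its Gaussian beams \cite{Ra} saturate \eqref{sogge} in polynomially short windows. By contrast, H\"older's inequality and \eqref{mainbound} show that a normalized cluster of width $\delta$ has mass $O(\delta)$ in each $\lambda^{-1/2}$-tube about a unit geodesic segment.
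\end{remark}

To our knowledge, no closed negatively curved manifold was known on which all eigenfunctions beat the bound $\lambda^{\mu(p)}(\log\lambda)^{-1/2}$ for some $2<p\le p_c$. Power savings are known for Hecke eigenfunctions on arithmetic surfaces; see \cite{IS}, and \cite{HH} for the critical exponent. The closest result with randomness is that of Ingremeau and Vogel \cite{IV}. They gain a power in $L^\infty$ after adding to the Laplacian a small random pseudodifferential operator which depends on the frequency. Here the operator is the Laplacian of one fixed metric. Kim and Tao \cite{KT} treat random covers of large degree, and Canzani and Galkowski \cite{CG} obtain logarithmic gains in Weyl's law for typical metrics.

To describe the proof, perturb the metric by an amount of order $1/\lambda$ in each cell of a grid of mesh $r$, with one parameter $v_i$ per cell. A wave following a path then acquires the phase $e^{-iv\cdot L}$, where $L_i$ is the time spent in the $i$-th cell. We follow a spherical wave by geometric optics only up to a time $T_0\approx\log\lambda$. By then it has split into many sheets, each of which has its own vector $L$. Of the later evolution we use just two facts: it is bounded on $L^2$, and \emph{it can only increase the numbers $L_i$}. Thus the Fourier transform in $v$ still records which route was taken during $[0,T_0]$. If the total time is a small power of $1/r$, few routes fit under any given $L$. So the sheets remain almost orthogonal as functions of the metric, long after geometric optics has been abandoned. The resulting kernel bounds are strong enough to be inserted into the bilinear estimates of \cite{BS19}.

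The propagation of individual sheets to a large multiple of $\log\lambda$ goes back to Anantharaman and Nonnenmacher \cite{An,AN}. The idea that a random perturbation gives them incoherent phases is central to \cite{IV}; see also \cite{ER}. Our passage from bounded overlap of Fourier supports to high moments is the classical argument found in \cite{Ru,Co}.

\subsection*{Outline of the work}
In \S\ref{S:fixed} we state the central estimate, Theorem \ref{T:flat}, for small perturbations of a fixed metric, and combine it with the results of \cite{BS19}. The main theorems are deduced in \S\ref{S:main}. The proof of Theorem \ref{T:flat} occupies \S\ref{S:cover}, which treats times up to $T_0$, and \S\ref{S:orth}, which treats later times. In \S\ref{S:anosov} we weaken the curvature hypothesis.

\subsection*{Finite smoothness}
The bound \eqref{sogge} holds for $C^{1,1}$ metrics \cite{Sm}. The two local results recalled in \S\ref{SS:review} are stated in the literature for a fixed smooth metric. Their proofs use a short time parametrix, stationary phase, and estimates for oscillatory integral operators. Once the order of the error terms is fixed, these involve only finitely many derivatives of the metric, and we use the results in this uniform form. We apply \eqref{HS} only to a fixed smooth metric.

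\begin{notation}
We write $\|\cdot\|_{p\to q}$ for the norm from $L^p$ to $L^q$. In \S\S\ref{S:fixed}, \ref{S:cover} and \ref{S:orth}, $\lambda$ is large and implicit constants are uniform over the family $\mathcal G$ introduced below. In an expression $R^C$, the exponent depends only on $d$. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$, where $N$ can be prescribed by taking $k_0$ large. One value of $N$, depending on $d,a,b$, suffices for the whole paper. Likewise, bounds in $C^n$ are only asserted, and only needed, for $n$ up to a threshold which tends to infinity with $k_0$.
\end{notation}

\section{Small perturbations of a fixed metric and the critical exponent}\label{S:fixed}
\subsection{The central estimate}
Let $\mathcal G$ be a family of metrics which, together with their inverses, are bounded in $C^{k_0}$. Assume that their sectional curvatures lie in $[-b^2,b^2]$, and that normal Jacobi fields with $Y(0)=0$ along unit speed geodesics satisfy
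\begin{equation}\label{jacobi}
|Y(t)|\gtrsim e^{a(t-s)}|Y(s)|,\qquad0\le s\le t.
\end{equation}
By Rauch's theorem this holds if the curvatures are at most $-a^2$. It implies that there are no conjugate points. Fix $\iota\in(0,1/100)$ such that $100\iota$ is less than the injectivity and convexity radii of all members of $\mathcal G$.

Let $0<\veps\le1/100$. We choose $\beta>0$ small in terms of $d$ and $\veps$. We then choose $k_0$ large and $\eta_0>0$ small in terms of $d,a,b,\beta$. Put
\[
R=\lambda^\beta,\qquad T_0=\frac da\log\lambda,
\]
and let $R^{-1/k_0}\le r<1$. Let $\psi_1,\dots,\psi_K\geq0$ be functions whose supports have diameter $O(r)$ and bounded overlap, and such that
\begin{equation}\label{cells}
\sum_i\psi_i\approx1,\qquad K\lesssim R,\qquad\|\psi_i\|_{C^{k_0}}\lesssim R.
\end{equation}
Fix $g\in\mathcal G$. For $v\in\RR^K$ write $V=\sum v_i\psi_i$. If $v$ lies in the cube $\cB=[-R^2,R^2]^K$, then $\|V\|_{C^{k_0}}\lesssim R^3$, and we define
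\[
g_v=(1+2V/\lambda)^{-1}g,\qquad P_v=\sqrt{-\Delta_{g_v}},\qquad E_t=\chi(P_v-\lambda)e^{-itP_v}.
\]
Here $\widehat\chi$ ranges over a bounded subset of $C_0^\infty(\RR)$. Norms, inner products and $P$ refer to $g$.

Take $W_0\in\mathcal S(\RR)$ with $\|W_0\|_2=1$ and $\supp\widehat{W_0}\subset[-1,1]$. Define a probability measure on $\RR^K$ by
\[
d\PP=|W(v)|^2dv,\qquad W(v)=\prod_iR^{-1/2}W_0(v_i/R).
\]
The rapid decay of $W_0$ gives, for every $m$,
\begin{equation}\label{tail}
\int_{\RR^K\setminus\cB}(1+|v|)^m\,d\PP\lesssim_m\lambda^{-m}.
\end{equation}

\begin{theorem}\label{T:flat}
Let $f\in L^2(M)$ be independent of $v$. For all $v\in\cB$ outside a set whose $\PP$-measure is $O_m(\lambda^{-m})$ for every $m$, we have
\[
|\langle E_t\delta_x,f\rangle|\lesssim R^C\|f\|_2,\qquad x\in M,\quad2T_0\le t\le r^{-\eta_0}.
\]
The exceptional set does not depend on $\chi$.
\end{theorem}

The trivial bound is $\lambda^{(d-1)/2}\|f\|_2$. We may assume that the range of $t$ is nonempty, so that $r\to0$ as $\lambda\to\infty$.

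It is convenient to work with $H_v=(P_v^2-\lambda^2)/(2\lambda)$, which is affine in $v$. The formula for a conformal change of the Laplacian gives
\begin{equation}\label{Hv}
H_v=H_0+V+B_v,\qquad B_v=\frac2\lambda VH_0+\frac{d-2}{2\lambda^2}\,\nabla V\cdot\nabla.
\end{equation}
The next lemma compares frequencies for $g_v$ and for $g$. Set
\[
\Pi=\one_{[\lambda-R^{12},\lambda+R^{12}]}(P).
\]

\begin{lemma}\label{L:freq}
Let $v\in\cB$, and suppose that $\|H_v^nh\|_2\lesssim_nR^{4n}$ for $0\le n\le k_0/4$. Then $(1-\Pi)h$ is negligible in $H^{d+2}(M)$.
\end{lemma}

\begin{proof}
Let $\mathcal D_n(A)$ be the class of operators $\sum_{|\alpha|\le n}c_\alpha(\lambda^{-1}\partial)^\alpha$ whose coefficients and their derivatives are $O(A)$. Then $H_v\in\mathcal D_2(\lambda)$, so $[H_v,\mathcal D_n(A)]\subset\mathcal D_{n+1}(A)$. By \eqref{Hv}, $H_0\in\mathcal D_0(1)H_v+\mathcal D_1(R^3)$. Induction gives $H_0^j\in\sum_{n\le j}\mathcal D_j(R^{3j})H_v^n$. Elliptic regularity for $\Delta_{g_v}$ then yields
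\[
\|H_0^jh\|_2\lesssim R^{3j}\sum_{n\le2j}\|H_v^nh\|_2\lesssim R^{11j}.
\]
Since $|H_0|\geq|P-\lambda|/2$, we get $\||P-\lambda|^n(1-\Pi)h\|_2\lesssim R^{12n-j}$ for $n\le j$. Take $n\le d+2$ and $j$ large.
\end{proof}

\subsection{Review of the local estimates}\label{SS:review}
Let $\widehat\rho\in C_0^\infty((\iota/4,\iota/2))$, and put $\sigma_\tau=\rho(\tau-P)$ for $\tau\approx\lambda$. By \cite[Lemma 5.1.3]{Sobook}, up to a negligible error,
\begin{equation}\label{parametrix}
\sigma_\tau(y,x)=\tau^{\frac{d-1}2}e^{i\tau d_g(x,y)}A_\tau(x,y),
\end{equation}
where $A_\tau$ has bounded derivatives and is supported where $\iota/8\le d_g\le3\iota/4$.

The second result is what Blair and Sogge establish in proving \cite[Theorem 3.2]{BS19}. Write $s=\min\{p_c/2,(p_c/2)'\}$, so that $s>1$.

\begin{proposition}[\cite{BS19}]\label{P:BS}
Let $\iota$ be sufficiently small and $\rho(0)=1$. Up to a negligible error, $\sigma_\tau$ is a sum of $O(1)$ operators $S$. Each comes with $O(\tau^{(d-1)/8})$ operators $S_\nu$, and the following hold. The operators $S$ and $S_\nu$ are uniformly bounded on $L^2$, the first derivatives of their kernels are bounded by a power of $\tau$, and
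\begin{gather}
\|S\|_{2\to\infty}\lesssim\tau^{\frac{d-1}2},\qquad\|S_\nu\|_{2\to\infty}\lesssim\tau^{\frac{d-1}2-\frac{d-1}{16}},\label{BS1}\\
\|Sh\|_{p_c}^2+\sum_\nu\|S_\nu h\|_{p_c}^2\lesssim\tau^{2/p_c}\|h\|_2^2.\label{BS2}
\end{gather}
Moreover, there is $c=c(d)>0$ such that for $\|h\|_2\le1$ and $0<\alpha\le\tau^{\frac{d-1}4+\frac18}$,
\begin{equation}\label{BS3}
\alpha\,|\{|Sh|>\alpha\}|^{1/p_c}\lesssim\Big(\sum_\nu\|S_\nu h\|_{p_c}^{2s}\Big)^{1/(2s)}+\tau^{1/p_c-c}.
\end{equation}
\end{proposition}

In the notation of \cite{BS19}, $S$ and $S_\nu$ are $\tilde\sigma_\tau$ and $\tilde\sigma_\tau Q_\nu$, acting on the microlocalization of $h$ used there. The $Q_\nu$ restrict directions to caps of radius $\tau^{-1/8}$. The size and support of the kernels in Lemma 4.3 of that paper give \eqref{BS1}. Its Proposition 3.1 and the linear estimate for $\tilde\sigma_\tau$ give \eqref{BS2}. The two terms in \eqref{BS3} are the bounds for the diagonal and off-diagonal parts of $(Sh)^2$ drawn from Lemmas 4.2 and 4.1 in \cite[\S4.1]{BS19}.

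\subsection{A power gain for long times}

\begin{corollary}\label{C:long}
There is $c_1=c_1(d)>0$ such that, for all $v\in\cB$ outside a set of $\PP$-measure $O(\lambda^{-2})$ and all $2T_0\le t\le r^{-\eta_0}$,
\begin{equation}\label{long}
\|E_t\|_{1\to\infty}\lesssim\lambda^{\frac{d-1}2+\veps},\qquad\|E_t\|_{p_c'\to p_c}\lesssim\lambda^{2/p_c-c_1}.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{sogge}, Lemma \ref{L:freq} applies to $h=\lambda^{(1-d)/2}E_t\delta_x$. So $(1-\Pi)E_t$ has a negligible kernel. The kernel of $\Pi E_t$ is $\langle E_t\delta_x,\Pi\delta_z\rangle$, and $\|\Pi\delta_z\|_2\lesssim R^6\lambda^{(d-1)/2}$. Apply Theorem \ref{T:flat} to $f=\Pi\delta_z$, with $z$ in a net whose mesh is a large negative power of $\lambda$. The kernel has a polynomial Lipschitz bound in $z$, so the first estimate follows if $\beta$ is small.

For the second, write $p=p_c$. Cutting the interval that defines $\Pi$ into short pieces, we express $\Pi$ as a sum of $O(R^{12})$ operators $\sigma_\tau m_\tau(P)$ with $|m_\tau|\le2$. Let $S$ be one of the pieces of $\sigma_\tau$, and put $Z=m_\tau(P)E_t$. As $\beta$ is small, it suffices to prove
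\begin{equation}\label{goal}
\|SZ\|_{p'\to p}\lesssim\lambda^{2/p-c}
\end{equation}
for some $c=c(d)>0$. By \eqref{sogge} we have $\|Z\|_{2\to2}\lesssim1$ and $\|Z\|_{p'\to2}\lesssim\lambda^{1/p}$.

The functions $(Sm_\tau(P))^*\delta_z$ and $(S_\nu m_\tau(P))^*\delta_z$ do not depend on $v$. Apply Theorem \ref{T:flat} to them, again with $z$ in a net. By \eqref{BS1},
\[
\|SZ\|_{1\to\infty}\lesssim\lambda^{\frac{d-1}2+\frac1{100}},\qquad\|S_\nu Z\|_{1\to\infty}\lesssim\lambda^{\frac{d-1}2-\frac1{20}}.
\]
Since $1-2/p=2/(d+1)$, interpolation with the $L^2$ bound gives
\begin{equation}\label{micro}
\|S_\nu Z\|_{p'\to p}\lesssim\lambda^{\frac2p-\frac1{10(d+1)}}.
\end{equation}

Now let $\|G\|_{p'}=\lambda^{-1/p}$. Split $G=G_1+G_2$, where $G_1$ is the part on which $|G|$ exceeds a level $\Lambda$. Then $\|G_1\|_1\le\Lambda^{1-p'}\|G\|_{p'}^{p'}$ and $\|G_2\|_2^2\le\Lambda^{2-p'}\|G\|_{p'}^{p'}$. We can therefore choose $\Lambda$ so that
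\[
\|G_2\|_2\le\lambda^{-\frac1{5(d-1)}},\qquad\|G_1\|_1\le\lambda^{-\frac{d-1}4+\frac1{10}}.
\]
By \eqref{BS2}, $\|SZG_2\|_p\lesssim\lambda^{1/p-1/(5(d-1))}$. For $h=ZG_1$ we have $\|h\|_2\lesssim1$ and $\|Sh\|_\infty\lesssim\lambda^{\frac{d-1}4+\frac{11}{100}}$. Hence \eqref{BS3} covers every level which $|Sh|$ attains. By \eqref{BS2} and \eqref{micro},
\[
\sum_\nu\|S_\nu h\|_p^{2s}\lesssim\lambda^{2/p}\max_\nu\|S_\nu h\|_p^{2s-2}\lesssim\lambda^{\frac{2s}p-\frac{2s-2}{10(d+1)}}.
\]
Thus the right side of \eqref{BS3} is $O(\lambda^{1/p-c})$. Integrating over the levels $\alpha\geq1$ costs only a logarithm, and \eqref{goal} follows with a smaller $c$.
\end{proof}

\section{Proof of the main theorems}\label{S:main}
\subsection{From small perturbations to almost every metric}\label{SS:BC}
For finite $k$, let $\kappa_j$ be a constant multiple of $2^{-j(k+1)}$. For $k=\infty$ we may assume that $\theta(\lambda)\geq1/\log\lambda$, and we let $\kappa_j$ be a constant multiple of $2^{-jn_j}$, where $n_j=\theta(2^j)^{-1/2}$. Let $Q(\lambda)$ be the largest $2^j$ with $\kappa_j\geq\lambda^{-1/2}$. For large $\lambda$ we have $Q\le\lambda$, and in the two cases respectively
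\begin{equation}\label{Qlarge}
Q\gtrsim\lambda^{1/(2k+2)},\qquad Q\gtrsim\lambda^{\sqrt{\theta(\lambda)}/3}.
\end{equation}
Let $r^{-1}=2^j$ be the largest power of $2$ not exceeding $Q^{\beta/k_0}$. Then $r^{-k_0}\le R$ and $\kappa_j\geq\lambda^{-1/2}$. By \eqref{Qlarge}, for large $\lambda$ the time $r^{-\eta_0}$ exceeds $\lambda^{\eta/k}$ (with $\eta$ small) in the first case, and $\lambda^{\theta(\lambda)}$ in the second.

Fix $g_0$ and $u$, and write $g^\omega=(u+\varphi)^{-1}g_0$. Let $\Omega_n$ be the event that $u+\varphi\geq1/n$ and the curvatures of $g^\omega$ lie in $[-b^2+1/n,-a^2-1/n]$. It suffices to argue on each $\Omega_n$, and, when $k=\infty$, for each rational pair $a,b$. Fix $\chi$. For an integer $\lambda$, let $\mathcal E_\lambda\subset\Omega_n$ be the event that \eqref{long}, with a suitable fixed constant, fails for the metric $g^\omega$, for some $t\in[2T_0,r^{-\eta_0}]$ and one of the functions $\chi(\cdot-\tau)$, $\overline\chi(\cdot-\tau)$ with $0\le\tau\le1$. We claim that $\mathcal E_\lambda$ has probability $O(\lambda^{-2})$.

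Freeze all coefficients in \eqref{model} except those of level $j$. Call the latter $\omega\in\RR^K$, and let $\mathcal E\subset[-1,1]^K$ be the corresponding slice of $\mathcal E_\lambda$. Put $h=2/(\lambda\kappa_j)\le2\lambda^{-1/2}$. By translation invariance of Lebesgue measure,
\begin{equation}\label{fubini}
|\mathcal E|\,\PP(\cB)=\int_{\RR^K}\PP\{v\in\cB:\omega+hv\in\mathcal E\}\,d\omega.
\end{equation}
Suppose that the integrand is nonzero at $\omega$. Then $\max|\omega_i|\le1+hR^2$, and $g^\omega$ is within $O(R^3/\lambda)$ in $C^{k_0}$ of a metric coming from $\Omega_n$. So $g=g^\omega$ belongs to a fixed family $\mathcal G$. The functions $\psi_i=\psi_{j,i}/(u+\varphi)$ satisfy \eqref{cells}, and with this choice $g^{\omega+hv}$ is exactly $g_v$. By Corollary \ref{C:long}, the integrand in \eqref{fubini} is $O(\lambda^{-2})$. Since $KhR^2\to0$, its support has volume $O(2^K)$. Also $\PP(\cB)\geq1/2$. Hence $2^{-K}|\mathcal E|\lesssim\lambda^{-2}$, which proves the claim.

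By the Borel--Cantelli lemma, almost surely only finitely many $\mathcal E_\lambda$ occur. The translates of $\chi$ account for nonintegral $\lambda$, and adjoints account for negative times. So almost surely on $\Omega_n$, the operators $\chi(P-\lambda)e^{-itP}$ of $g^\omega$ satisfy \eqref{long} for all large real $\lambda$ and $2T_0\le|t|\le r^{-\eta_0}$. This proves Theorem \ref{T:kernel}.

\subsection{Spectral projections}
It suffices to prove Theorems \ref{T:smooth} and \ref{T:finite} for $2<p\le p_c$. Indeed, for larger $p$ we have $\mu(p)=\mu(p_c)+d(1/p_c-1/p)$ and $\|e^{\lambda^{-2}\Delta}\|_{p_c\to p}\lesssim\lambda^{d(1/p_c-1/p)}$. We may also assume that $\lambda$ is large and that $T=1/\delta\geq T_0$. Otherwise \eqref{mainbound} follows from \eqref{HS}, and \eqref{finitebound} from \eqref{sogge}.

Choose $\chi\geq0$ with $\chi\geq1$ on $[0,1]$ and $\supp\widehat\chi\subset[-1,1]$. Then
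\[
\|\one_{[\lambda,\lambda+\delta]}(P)\|_{2\to p}^2\le\|\chi(P-\lambda)\chi(T(P-\lambda))\|_{p'\to p},
\]
and the operator on the right equals
\[
\frac1{2\pi T}\int_{-T}^T\widehat\chi(t/T)\,\chi(P-\lambda)e^{it(P-\lambda)}\,dt.
\]
Split the integral by inserting $\zeta(t/T_0)$ and $1-\zeta(t/T_0)$, where $\zeta\in C_0^\infty(\RR)$ equals one on $[-2,2]$.

In the second part, interpolate \eqref{long} with the $L^2$ bound. This gives a norm $O(\lambda^{2\mu(p)-c(p)})$ with $c(p)>0$. That is $O(\delta\lambda^{2\mu(p)})$, provided that we take $\eta\le c(p)$ in Theorem \ref{T:finite}.

The first part is $m(P-\lambda)$, where
\[
|m(\tau)|\lesssim\delta T_0\,\chi(\tau)\,(1+T_0|\tau|)^{-2}.
\]
The region $|\tau|>\lambda^{1/2}$ is harmless by \eqref{sogge} and the decay of $\chi$. Cut the rest into intervals of length $1/T_0$. If the metric is smooth, \eqref{HS} bounds the sum of their contributions by $O(\delta\lambda^{2\mu(p)})$. In finite smoothness, \eqref{sogge} bounds it by $O(\delta T_0\lambda^{2\mu(p)})$. This proves \eqref{mainbound} and \eqref{finitebound}. It remains to prove Theorem \ref{T:flat}.

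\section{Spherical waves on the universal cover}\label{S:cover}
We return to the setting of \S\ref{S:fixed}. Lift $g$, $\psi_i$ and $H_v$ to the universal cover $\tilde M$, and let $\Gamma$ be the group of deck transformations. For $z\in\tilde M$ put $\varrho=d_g(z,\cdot)$ and $X=\nabla\varrho$, and let $\Psi_t$ be the flow of $X$. Let $J=J(z,\cdot)$ be the volume density in polar coordinates about $z$. Thus $X\log J=\Delta\varrho$. Recall that $J(z,y)=J(y,z)$ \cite[Chapter 6]{Bes}. For $\varrho(y)>t$, define the \emph{occupation vector} $\ell(t,y)\in[0,\infty)^K$ by
\[
\ell_i(t,y)=\int_0^t\psi_i(\Psi_{-s}y)\,ds,\qquad\text{so that}\quad(\partial_t+X)(v\cdot\ell)=V.
\]

\subsection{Geometric optics up to time $T_0$}

\begin{lemma}\label{L:deriv}
On $\{\iota/10\le\varrho\le T_0+7\}$, the derivatives of $\varrho$ and $\log J$ of each positive order are bounded by a power of $T_0$. If $(\partial_t+X)q=F$ on the region $0\le t\le T_0$, $\iota/10\le\varrho-t\le7$, then on that region
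\[
\|q(t)\|_{C^n}\lesssim T_0^{C_n}\Big(\|q(0)\|_{C^n}+\sup_s\|F(s)\|_{C^n}\Big).
\]
\end{lemma}

\begin{proof}
The differential of $\Psi_{-s}$ preserves $X$ and sends $Y(t)$ to $Y(t-s)$ for normal Jacobi fields vanishing at $z$. By \eqref{jacobi} it is uniformly bounded for $s\geq0$. Hence, along each ray, a covariant tensor $A$ is bounded by a constant times its initial size plus the integral of the size of its Lie derivative $\mathcal L_XA$.

The Hessian of $\varrho$ is bounded for $\varrho\geq\iota/10$, since there are no conjugate points and the curvature is bounded below \cite[\S2]{Eb}. For $n\geq3$, differentiate $|\nabla\varrho|^2=1$ a total of $n$ times and commute derivatives. The terms with at least $n$ derivatives on one factor combine to give $2\mathcal L_X\nabla^n\varrho$. Thus $\mathcal L_X\nabla^n\varrho$ is a polynomial in $\nabla\varrho,\dots,\nabla^{n-1}\varrho$, the curvature, and its derivatives. Induction gives the claim for $\varrho$.

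For any function $q$, the difference $\mathcal L_X\nabla^nq-\nabla^nXq$ is linear in the derivatives of $q$ of order less than $n$, with coefficients that have just been bounded. A second induction proves the transport estimate. Applied to $X\log J=\Delta\varrho$, it also proves the claim for $\log J$.
\end{proof}

A \emph{spherical wave} centered at $z$ is a function, independent of $v$, of the form
\begin{equation}\label{spherical}
\phi=e^{i\lambda\varrho}A,\qquad\supp A\subset\{\iota/10\le\varrho\le7\},\qquad\|A\|_{C^n}\lesssim_nR^{4n}.
\end{equation}

\begin{lemma}\label{L:wkb}
Let $\phi$ be a spherical wave. For $v\in\RR^K$ and $0\le t\le T_0$ there is a function
\[
w_v(t,y)=e^{i\lambda\varrho}J^{-1/2}e^{-iv\cdot\ell(t,y)}q_v(t,y),\qquad w_v(0)=\phi,
\]
supported in $\Psi_t(\supp A)$, with the following properties. The factor $q_v$ is a polynomial in $v$ of bounded degree, whose coefficients are bounded by a power of $\lambda$. If $v\in\cB$, then $(i\partial_t-H_v)w_v$ is negligible in $L^\infty$, and
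\begin{equation}\label{leading}
\|q_v-(J^{1/2}A)\circ\Psi_{-t}\|_{C^{d+1}}\lesssim\lambda^{-1/2},\qquad\|e^{-iv\cdot\ell}q_v\|_{C^{d+1}}\lesssim R^C.
\end{equation}
\end{lemma}

\begin{proof}
Since $|X|=1$ and $X\log J=\Delta\varrho$, conjugation by $e^{i\lambda\varrho}J^{-1/2}$ turns $H_0$ into $-iX-(2\lambda)^{-1}J^{1/2}\Delta J^{-1/2}$. By \eqref{Hv}, conjugation by $e^{i\lambda\varrho}J^{-1/2}e^{-iv\cdot\ell}$ therefore turns $i\partial_t-H_v$ into
\[
i(\partial_t+X)-\lambda^{-1}D_v.
\]
Here $D_v$ is a second order differential operator whose coefficients are polynomials of degree at most $3$ in $v$. For $v\in\cB$, Lemma \ref{L:deriv} shows that $\|v\cdot\ell\|_{C^n}\lesssim R^3T_0^{C_n}$, and so these coefficients are $O(R^{10})$ in $C^n$.

Let $q_{(0)}=(J^{1/2}A)\circ\Psi_{-t}$, and solve $i(\partial_t+X)q_{(j)}=D_vq_{(j-1)}$ with zero initial data. Each $q_{(j)}$ is a polynomial in $v$. For $v\in\cB$, Lemma \ref{L:deriv} gives $\|q_{(j)}\|_{C^n}\lesssim R^{4n+20j+1}$. Take $q_v=\sum_{j<N}\lambda^{-j}q_{(j)}$ with $N$ large. Since $J\gtrsim1$, the error is $O(\lambda^{-N}R^{20N})$, and all the assertions follow.
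\end{proof}

\subsection{A Bessel inequality for the sheets}
From now on $\phi$ is a spherical wave centered at $\tilde x$ and supported in $\{\varrho\le\iota\}$. We abbreviate $w_v=w_v(T_0,\cdot)$. Let $D$ be a measurable subset of a ball $B(o,\iota)\subset\tilde M$. The \emph{sheets} over $D$ are the functions $y\mapsto w_v(\gamma y)$, $\gamma\in\Gamma$. Their total mass is $O(1)$. The next lemma says that this mass is spread over essentially all of the $\lambda^{d-1}$ available dimensions. The directions in which the sheets arrive need not vary smoothly, so we use unitarity in place of stationary phase.

\begin{lemma}\label{L:bessel}
For $v\in\cB$ and $h\in L^2(D)$,
\[
\sum_{\gamma\in\Gamma}\Big|\int_Dw_v(\gamma y)h(y)\,dy\Big|^2\lesssim R^C\lambda^{1-d}\|h\|_2^2.
\]
\end{lemma}

\begin{proof}
Put $z_\gamma=\gamma^{-1}\tilde x$, and keep only those $\gamma$ whose sheet is nonzero. On $B(o,1)$,
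\[
w_v(\gamma y)=e^{i\lambda d_g(z_\gamma,y)}J(z_\gamma,y)^{-1/2}c_\gamma(y),\qquad\|c_\gamma\|_{C^{d+1}}\lesssim R^C.
\]
Let $\mathcal O$ be the union of the disjoint balls $B(z_\gamma,1/R)$. Then $|d_g(z,y)-T_0|\le2$ on $\mathcal O\times B(o,1)$, and $|\mathcal O|\lesssim e^{(d-1)bT_0}$.

We first consider a continuous family of reference waves. Take $\zeta\in C_0^\infty((1,7))$ equal to one on $[2,6]$, and let $\phi_z=e^{i\lambda\varrho}J^{-1/2}\zeta(\varrho)$, centered at $z$. The mixed Hessian of the distance has rank $d-1$, uniformly on the support. H\"ormander's $L^2$ estimate \cite[Theorem 2.1.1]{Sobook}, applied locally in $d-1$ variables, gives
\[
\int_{\tilde M}|\langle\phi_z,F\rangle|^2dz\lesssim\lambda^{1-d}\|F\|_{L^2(\tilde M)}^2.
\]
By unitarity the same holds with $e^{-i(T_0-4)H_0}\phi_z$ in place of $\phi_z$. By Lemma \ref{L:wkb} with $v=0$ and Duhamel's formula, this function equals $e^{i\lambda\varrho}J^{-1/2}q^z$ up to a negligible error in $L^2$. For $z\in\mathcal O$ we have $q^z=1+O(\lambda^{-1/2})$ in $C^{d+1}(B(o,1))$. Consequently the kernel
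\[
e^{i\lambda d_g(z,y)}J(z,y)^{-1/2}q^z(y)
\]
has norm $O(\lambda^{(1-d)/2})$ from $L^2(D)$ to $L^2(\mathcal O)$.

Next we correct the amplitude. For $z\in B(z_\gamma,1/R)$ set
\[
m_z(y)=\frac{J(z,y)^{1/2}\,c_\gamma(y)}{J(z_\gamma,y)^{1/2}\,q^z(y)}.
\]
Lemma \ref{L:deriv} and the symmetry of $J$ show that $J(z,y)\approx J(z_\gamma,y)$ and that $\|m_z\|_{C^{d+1}(B(o,1))}\lesssim R^C$. So on $D$ the function $m_z$ has a Fourier expansion in $y$ with coefficients $O(R^C(1+|n|)^{-d-1})$, uniformly in $z$. Multiplying the kernel by $m_z(y)$ thus increases its norm by a factor $O(R^C)$. We conclude that
\begin{equation}\label{nearly}
e^{i\lambda d_g(z,y)}J(z_\gamma,y)^{-1/2}c_\gamma(y)
\end{equation}
has norm $O(R^C\lambda^{(1-d)/2})$.

Finally we correct the phase. By \eqref{jacobi}, the points $z$ and $z_\gamma$ subtend an angle $O(e^{-aT_0})=O(\lambda^{-d})$ at $y$. This bounds the gradient in $y$ of $d_g(z,y)-d_g(z_\gamma,y)$. Hence \eqref{nearly} equals $w_v(\gamma y)$ times a unimodular function of $z$, plus an error $O(R^C\lambda^{1-d}J(z,y)^{-1/2})$. In polar coordinates about $y$ we see that $\int_{\mathcal O}J(z,y)^{-1}dz\lesssim1$. So the error has Hilbert--Schmidt norm $O(R^C\lambda^{1-d})$. Each ball in $\mathcal O$ has volume comparable to $R^{-d}$, and the lemma follows.
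\end{proof}

\section{Almost orthogonality in the space of metrics}\label{S:orth}
\subsection{Recovering a geodesic from an occupation vector}
Keep $\tilde x$ and $D$ as above. For $\gamma\in\Gamma$, let $\Sigma_\gamma$ be the set of $L\in\RR^K$ such that
\[
L\geq\ell(T_0,\gamma y)\quad\text{for some }y\in\overline D\text{ with }\iota/10\le\varrho(\gamma y)-T_0\le\iota,
\]
the inequality being understood coordinatewise. This is a closed subset of $[0,\infty)^K$, and it is stable under the addition of nonnegative vectors.

\begin{lemma}\label{L:count}
A vector $L$ with $\sum_iL_i\le r^{-2\eta_0}$ belongs to at most $R$ of the sets $\Sigma_\gamma$.
\end{lemma}

\begin{proof}
We may assume $L\geq0$. Let $\Phi_s$ be the geodesic flow on the unit tangent bundle $SM$. For $\xi\in SM$, let $\ell_i^\xi$ be the integral of $\psi_i$ over the geodesic segment of length $\iota$ with initial vector $\xi$. By \eqref{cells}, $\sum_i\ell_i^\xi\geq c>0$. Let $\mathcal Z=\{\xi:\ell^\xi\le L\}$. A \emph{box} will mean the $r^{1/2}$-neighborhood in $SM$ of an orbit segment $\{\Phi_s\xi:|s|\le3\iota\}$. We first show that $\mathcal Z$ is covered by $O(r^{-2\eta_0})$ boxes.

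Suppose that the segment of $\xi'$ passes within $O(r)$ of the segment of $\xi$ at two times which differ by $h\gg r$. Then the two segments make an angle $O(r/h)$, so $\xi'$ is within $O(r/h)$ of $\Phi_s(\pm\xi)$ for some $|s|\le3\iota$. If $\xi'$ lies outside the boxes of $\xi$ and $-\xi$, this forces $h\lesssim r^{1/2}$, and hence
\begin{equation}\label{overlap}
\sum_i\min(\ell_i^\xi,\ell_i^{\xi'})\lesssim r^{1/2}.
\end{equation}
Select $\xi_1,\dots,\xi_n\in\mathcal Z$ successively, each outside the boxes of its predecessors and of their negatives. For nonnegative numbers we have $\max_jx_j\geq\sum_jx_j-\sum_{j<j'}\min(x_j,x_{j'})$. Together with \eqref{overlap}, this gives
\[
r^{-2\eta_0}\geq\sum_i\max_j\ell_i^{\xi_j}\geq cn-Cn^2r^{1/2}.
\]
If $\eta_0\le1/8$ and $r$ is small, this fails for $n=\lceil3r^{-2\eta_0}/c\rceil$. So the selection stops before then, which yields the cover.

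The Lipschitz constant of $\Phi_s$ is at most $e^{(1+b^2)|s|}$. Thus two geodesics whose initial vectors lie in the same box stay within $7\iota$ of each other for a time
\[
s_0=\frac{\log(1/r)}{4(1+b^2)}.
\]
Now let $L\in\Sigma_\gamma$, and choose a corresponding $y$. Consider the last $T_0$ units of the geodesic from $\tilde x$ to $\gamma y$, projected to $M$ and parametrized by $[0,T_0]$. Its tangent vectors at times in $[0,T_0-\iota]$ belong to $\mathcal Z$. At each multiple of $s_0$ in this interval, record a box of the cover that contains the tangent vector.

This record determines $\gamma$. Indeed, if $\gamma$ and $\gamma'$ have the same record, then the two projected segments are within $9\iota$ of each other at all times. Their lifts start within $\iota$ of $\tilde x$, so by continuity the lifts also stay within $9\iota$. Hence $d_g(\gamma o,\gamma'o)\le11\iota$, and $\gamma=\gamma'$. The number of possible records is at most
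\[
(Cr^{-2\eta_0})^{1+T_0/s_0}\le r^{-3\eta_0}\exp\big(12(1+b^2)\eta_0T_0\big).
\]
This is at most $R$ if $\eta_0$ is small in terms of $d,a,b,\beta$.
\end{proof}

\subsection{Long time evolution of a spherical wave}
Since $\phi$ is supported within $\iota$ of its center, we may regard it as a function on $M$.

\begin{proposition}\label{P:moment}
Let $\|f\|_2=1$ and $T_0\le t\le2r^{-\eta_0}$. For every integer $m\geq1$,
\[
\Big(\int_\cB|\langle e^{-itH_v}\phi,f\rangle|^{2m}\,d\PP\Big)^{1/(2m)}\lesssim_mR^C\lambda^{\frac{1-d}2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: decomposition into sheets.} Let $v\in\cB$. The group $e^{-itH_v}$ is unitary for the volume of $g_v$, and so is uniformly bounded on $L^2(M)$. At most $O(e^{(d-1)bT_0})$ sheets lie over any point. So Lemma \ref{L:wkb} and Duhamel's formula on $M$ give
\[
e^{-iT_0H_v}\phi=\sum_\gamma w_v(\gamma\,\cdot)
\]
up to a negligible error in $L^2$.

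Direct differentiation of \eqref{spherical} shows that $\|H_v^n\phi\|_2\lesssim R^{4n}$. These bounds persist under the evolution. By Lemma \ref{L:freq}, $e^{-itH_v}\phi$ therefore solves
\[
i\partial_th=(H_0+V+B_v\Pi)h
\]
up to a negligible error. Note that $\|B_v\Pi\|_{2\to2}\lesssim R^{14}/\lambda$ and $t\le R$. With $t_1=t-T_0$ and $N$ large, define the truncated Dyson series
\[
U_v=\sum_{n<N}(-i)^n\int e^{-is_0(H_0+V)}B_v\Pi\,e^{-is_1(H_0+V)}\cdots B_v\Pi\,e^{-is_n(H_0+V)}\,ds_1\cdots ds_n,
\]
where $s_j\geq0$ and $s_0+\dots+s_n=t_1$. For $v\in\cB$ we have $\|U_v\|_{2\to2}\le2$, and $e^{-itH_v}\phi-U_ve^{-iT_0H_v}\phi$ is negligible.

Partition $M$ into $O(1)$ sets $D$, each contained in a ball of radius $\iota$, and identify each with one of its lifts. It suffices to estimate, for a single $D$, the sum of the functions
\[
F_\gamma(v)=\big\langle U_v\big(\one_D\,w_v(\gamma\,\cdot)\big),f\big\rangle.
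\]
These are defined for all $v\in\RR^K$, and $\sum_\gamma|F_\gamma(v)|$ is bounded by a fixed power of $\lambda(1+|v|)$. For $v\in\cB$, apply Lemma \ref{L:bessel} with $h=\overline{U_v^*f}$. It does not matter that $h$ depends on $v$. Using \eqref{tail} outside $\cB$, we obtain
\begin{equation}\label{square}
\int_{\RR^K}\Big(\sum_\gamma|F_\gamma|^2\Big)^m\,d\PP\lesssim_m(R^C\lambda^{1-d})^m.
\end{equation}

\emph{Step 2: the frequencies of $F_\gamma$.} Call $L$ a \emph{frequency} of a tempered function on $\RR^K$ if $-L$ lies in the support of its Fourier transform. Thus $e^{-iv\cdot L}$ has the single frequency $L$.

The operator $U_v$ is an entire function of $v\in\mathbb C^K$. Since $H_0$ is self-adjoint, $\|e^{-is(H_0+V)}\|_{2\to2}\le\exp(s\max_M\operatorname{Im}V)$ for $s\geq0$. As $B_v\Pi$ is linear in $v$, it follows that
\[
\|U_v\|_{2\to2}\le C_\lambda(1+|v|)^N\exp\Big(t_1\max_{y\in M}\sum_i\psi_i(y)\operatorname{Im}v_i\Big).
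\]
By the Paley--Wiener--Schwartz theorem, the frequencies of any matrix element of $U_v$ lie in the convex hull of the vectors $t_1(\psi_i(y))_i$, $y\in M$. In particular they are nonnegative, and their coordinates have sum $O(t)$.

For fixed $y$, the function $w_v(\gamma y)$ is $e^{-iv\cdot\ell(T_0,\gamma y)}$ times a polynomial. Approximate $\one_Dw_v(\gamma\,\cdot)$ by step functions of $y$. The resulting approximations to $F_\gamma$ converge locally uniformly with a uniform polynomial bound, and hence as tempered distributions. Since $\Sigma_\gamma$ is closed, we conclude that
\begin{equation}\label{support}
\text{every frequency $L$ of $F_\gamma$ lies in $\Sigma_\gamma$ and has }\sum_iL_i\lesssim t.
\end{equation}

\emph{Step 3: bounded overlap.} Expand
\[
W\Big(\sum_\gamma F_\gamma\Big)^m=\sum_{\gamma_1,\dots,\gamma_m}WF_{\gamma_1}\cdots F_{\gamma_m}.
\]
Each term is in $L^2(\RR^K)$, and the frequencies of $W$ lie in $[-1/R,1/R]^K$. Let $L$ be a frequency of the term indexed by $\gamma_1,\dots,\gamma_m$, and put $L'=L+R^{-1}(1,\dots,1)$. By \eqref{support}, $L'$ is the sum of a nonnegative vector and one vector from each $\Sigma_{\gamma_j}$. All these vectors are nonnegative, so $L'$ belongs to \emph{each} $\Sigma_{\gamma_j}$. Moreover,
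\[
\sum_iL_i'\lesssim mt+K/R\lesssim mr^{-\eta_0}.
\]
Once $\lambda$ is large in terms of $m$, Lemma \ref{L:count} applies to $L'$. It shows that each $L$ is a frequency of at most $R^m$ terms. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\[
\int\Big|\sum_\gamma F_\gamma\Big|^{2m}d\PP\le R^m\sum_{\gamma_1,\dots,\gamma_m}\int|F_{\gamma_1}\cdots F_{\gamma_m}|^2\,d\PP=R^m\int\Big(\sum_\gamma|F_\gamma|^2\Big)^md\PP.
\]
Together with \eqref{square}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{T:flat}}
Let $\|f\|_2=1$. The function $x\mapsto\langle E_t\delta_x,f\rangle$ has a Lipschitz constant polynomial in $\lambda$. It therefore suffices to treat the points of a net of polynomial cardinality, and hence a single $x$.

Apply a partition of unity to $\widehat\chi$. This writes $E_t$ as a combination, with $O(1)$ bounded coefficients, of operators $e^{-it'(P_v-\lambda)}\rho(\lambda-P_v)$, where $|t'-t|\lesssim1$ and $\widehat\rho\in C_0^\infty((\iota/4,\iota/2))$. Next,
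\[
e^{-it'(P_v-\lambda)}=e^{-it'H_v}\,e^{it'(P_v-\lambda)^2/(2\lambda)}.
\]
Expand the last factor in a Taylor series, noting that $t'/\lambda\le\lambda^{-1/2}$ and that multiplying $\rho$ by a polynomial does not enlarge $\supp\widehat\rho$. Up to a negligible error, we are left with $O(1)$ terms of the form
\[
\langle e^{-it'H_v}\rho(\lambda-P_v)\delta_x,f\rangle,\qquad T_0\le t'\le2r^{-\eta_0}.
\]

Now use \eqref{parametrix} for the metric $g_v$. On the support of the amplitude, $\lambda(d_{g_v}-d_g)$ is $O(R^3)$ in $C^n$. So up to a negligible error,
\[
\rho(\lambda-P_v)\delta_x=\lambda^{\frac{d-1}2}e^{i\lambda d_g(x,\cdot)}A_v,\qquad\|A_v\|_{C^n}\lesssim R^{3n}.
\]
Expand $A_v$ in a Fourier series in coordinates about $x$. Multiply by a fixed cutoff which is supported in $\{\iota/10\le d_g(x,\cdot)\le\iota\}$ and equals one on $\supp A_v$. The modes of frequency greater than $R^4$ have a negligible sum. Hence $e^{i\lambda d_g(x,\cdot)}A_v$ is, up to a negligible error, a combination with bounded coefficients of $O(R^{4d})$ spherical waves $\phi$ that depend on neither $v$ nor $\chi$.

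For each such $\phi$ and each $t'$, Proposition \ref{P:moment} and Chebyshev's inequality give
\[
|\langle e^{-it'H_v}\phi,f\rangle|\le R^{C+1}\lambda^{\frac{1-d}2}
\]
outside a set of measure $O_m(R^{-2m})$, for every $m$. The left side has Lipschitz constant $O(R^4)$ in $t'$, so one more net makes the bound simultaneous in $t'$. Summing over $\phi$ proves Theorem \ref{T:flat}, and with it Theorems \ref{T:smooth}--\ref{T:kernel}.\qed

\section{Anosov metrics}\label{S:anosov}
The sign of the curvature entered only through \eqref{jacobi}, and through \eqref{HS}, which served to remove a logarithm. The condition \eqref{jacobi} holds whenever the geodesic flow is Anosov.

Indeed, in that case there are no conjugate points, and the vertical bundle is transverse to the stable and unstable bundles \cite{Kl,Eb}. After a fixed time $t_0$, the flow therefore carries vertical vectors into a narrow invariant cone about the unstable bundle. In this cone vectors expand exponentially and $|Y|\approx|Y|+|Y'|$. For $t\le t_0$, the absence of conjugate points gives $|Y(t)|\approx t|Y'(0)|$. Together these facts yield \eqref{jacobi}, and they hold uniformly on a $C^2$ neighborhood of the metric. Using countably many such neighborhoods to define the events $\Omega_n$ in \S\ref{SS:BC}, we obtain the following.

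\begin{theorem}\label{T:anosov}
Almost every $C^\infty$ metric with Anosov geodesic flow satisfies \eqref{kernelbound}, and satisfies the estimate in \eqref{finitebound} for $\lambda^{-\theta(\lambda)}\le\delta\le1$. Every smooth Anosov metric has a $C^2$ neighborhood in which the conclusion of Theorem \ref{T:finite} holds for almost every $C^k$ metric, once $k$ is sufficiently large.
\end{theorem}

\begin{remark}
By Contreras and Mazzucchelli \cite{CM}, a $C^2$-generic metric on a closed surface either has an elliptic closed geodesic or is Anosov. In the first case, windows of width $\lambda^{-o(1)}$ give no gain at all over \eqref{sogge} for $p\le p_c$, by Remark \ref{R:elliptic}. So on surfaces the Anosov condition is essentially the weakest $C^2$-open hypothesis under which Theorem \ref{T:anosov} can hold.
\end{remark}

\begin{remark}
The method says nothing about a metric specified in advance, such as one of constant curvature. Nor does it give a fixed power saving in the $C^\infty$ class. Lemma \ref{L:count} needs the time to be at most a power of the number of cells, and a smooth perturbation can act independently on only $\lambda^{o(1)}$ cells at frequency $\lambda$.
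\end{remark}

\end{document}
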